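# A converse of the Lefschetz–Hopf theorem for the periodic points of diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a diffeomorphism of a closed, simply connected manifold of dimension at least $10$. We prove that $f$ is isotopic to a $C^\infty$ diffeomorphism which, for every $n$, has exactly one periodic orbit of least period $n$ if $\sum_{k\mid n}\mu(n/k)L(f^k)\ne0$, and none otherwise. Consequently $f$ can be freed of periodic points by an isotopy if and only if all the Lefschetz numbers $L(f^n)$ vanish. It is isotopic to a diffeomorphism with finitely many periodic points if and only if these numbers are bounded. Moreover, the growth rate inequality of Shub and Sullivan fails in every such isotopy class in which the Lefschetz numbers grow exponentially.

## 1. Introduction.

Let $M$ be a closed smooth manifold and $f\colon M\to M$ a map. In this paper *smooth* means $C^\infty$, diffeomorphisms are smooth, and *period* means least period. With $\mu$ the Möbius function, define
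$$a_n(f)=\frac1n\sum_{k\mid n}\mu(n/k)\,L(f^k),\qquad\text{so that}\qquad L(f^n)=\sum_{k\mid n}k\,a_k(f).$$
These numbers are integers [7]. By the Lefschetz–Hopf theorem (see [1]), $L(f^n)$ is the sum of the indices of the fixed points of $f^n$ when these are finite in number. Thus $a_n(f)$ is an algebraic count of the orbits of period $n$.

In 1974, Shub and Sullivan [17] proved that a $C^1$ map with unbounded $L(f^n)$ has infinitely many periodic points. They asked whether a smooth map must satisfy
$$\limsup \tfrac1n\log\#\mathrm{Fix}(f^n)\ \ge\ \limsup\tfrac1n\log|L(f^n)|.\tag{1.1}$$

We show that a single orbit can account for each nonzero $a_n(f)$, for all $n$ at once.

**Theorem 1.1.** *Let $M$ be a closed, simply connected manifold of dimension $m\ge10$. Every diffeomorphism $f$ of $M$ is isotopic to a diffeomorphism which, for each $n\ge1$, has exactly one periodic orbit of period $n$ if $a_n(f)\neq0$, and none if $a_n(f)=0$.*

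This gives converses to the theorems of Lefschetz and of Shub and Sullivan.

**Corollary 1.2.** *For $M$ and $f$ as above, $f$ is isotopic to a diffeomorphism without periodic points if and only if $L(f^n)=0$ for all $n$. It is isotopic to a diffeomorphism with finitely many periodic points if and only if the sequence $L(f^n)$ is bounded.*

Indeed, if $L(f^n)$ is bounded, then the integers $a_n(f)$ tend to zero.

**Corollary 1.3.** *Every isotopy class of diffeomorphisms of such a manifold contains a diffeomorphism $g$ with $\#\mathrm{Fix}(g^n)\le n(1+\log n)$ for all $n$. Hence (1.1) fails in every class for which its right side is positive.*

One such class is that of $(a,b,z)\mapsto(aba,ab,z)$ on $S^3\times S^3\times S^4$, where $S^3$ is the group of unit quaternions. Hyperbolic automorphisms of tori show that some hypothesis on the fundamental group is needed. We do not know the least dimension for which Theorem 1.1 holds.

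The closest earlier results concern finitely many periods. Kelly [11] minimized the fixed points of a homeomorphism by isotopy in high dimensions. Jezierski [10] minimized the fixed points of one iterate of a map by homotopy. For simply connected manifolds and each given $r$, Graff and Jezierski [8] found a homotopic $C^1$ map with few periodic points up to period $r$, but their map depends on $r$. Babenko and Bogatyi [2] proved that, for a $C^1$ map with unbounded Lefschetz numbers, the number of orbits of period at most $n$ grows at least linearly. By Theorem 1.1 this order of growth is attained in every class under consideration. For positive results on (1.1), mostly for special maps of spheres and surfaces, see [3], [9], [15], [21].

Our proof uses two operations on invariant sets that correspond to the Homotopy and Cofibration Axioms of Arkowitz and Brown [1]. Section 2 shows that an infinite sequence of these operations can be carried out by one smooth map, provided its limit has no periodic points. Sections 3 and 4 construct such a sequence for a horseshoe, removing the periods one at a time. Section 5 collects all the Lefschetz numbers of $f$ in a single horseshoe.

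We borrow Wilson's plugs [20], Krieger's coding theorems [12], and the fitting procedure of Smale [19] and of Shub and Sullivan [18]. The realization of shift automorphisms as monodromy goes back to [5]. The use of finitely many reversible gates follows [4] and [16].

## 2. Chains of isolated invariant sets.

In this section $U\subseteq\mathbb R^d$ is open, and $g\colon U\to\mathbb R^d$ is a smooth embedding such that $U\cap g(U)$ is bounded.

A compact set $S$ is an *isolated invariant set* [6] if it has a compact neighborhood $N$ such that $S$ consists of the points whose entire orbits lie in $N$. Such an $N$ is called *isolating*. Given embeddings $G_s$, with $s$ in a compact interval, sets $S_s$ form a *continuation* if $\bigcup S_s\times\{s\}$ is an isolated invariant set of $(y,s)\mapsto(G_s(y),s)$.

A *chain* for $g$ consists of a smooth family $A_s$, $s\in\mathbb R$, of diffeomorphisms of $\mathbb R^d$ supported in a fixed compact set, together with sets $S_s$, $0\le s<1$, in a fixed compact subset of $U$. Writing $G_s=A_sg$, we require the following.

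1. For some $c>0$, we have $A_s=\mathrm{id}$ when $s\le4c$, and $S_s$ contains all periodic points of $g$ when $0\le s\le 4c$.
2. There is a set of *jump times* in $(4c,1)$, accumulating at most at $1$. The $S_s$ form a continuation over every compact interval without jump times.
3. Near a jump time, $G_s$ is constant and $S_s$ is constant on either side. One of the two sets contains the other and is the value at the jump time. Their difference contains only finitely many periodic orbits, called the *exceptional orbits* of the jump.
4. We have $A_s=A_1$ for $s\ge1$. The set $S_\infty$ of limit points of $S_s$ as $s\to1$ contains no periodic orbit of $G_1$.

We use Wilson's construction [20] in the following form.

**Lemma 2.1 (Wilson).** *Let $X$ be a smooth vector field without zeros on an open set $O\subseteq\mathbb R^3$, and let $C\subset O$ be compact. Then $X$ can be changed inside finitely many disjoint flow boxes in $O$, called plugs, to a smooth field $X'$ without zeros such that:*

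*(i) the plugs contain only finitely many closed orbits of $X'$;*

*(ii) an $X'$-trajectory that enters and leaves a plug does so at the ends of an $X$-trajectory in the plug;*

*(iii) the forward $X$-trajectory in $O$ of each point of $C$ enters a plug at a point whose $X'$-trajectory never leaves that plug.*

We say that $X'$ is obtained by *blocking* $C$. A closed curve that follows $X'$ while in $O$, and is not contained in a plug, can be *straightened* by substituting the $X$-trajectories of (ii). By (iii), the straightened curve misses $C$.

**Theorem 2.2.** *Suppose a chain for $g$ is given and $0<\lambda<1$. Then there is a diffeomorphism $\alpha$ of $\mathbb R^d\times\mathbb R^3$, joined to the identity by a compactly supported isotopy, such that the periodic orbits of*
$$F(y,q)=\alpha(g(y),\lambda q)$$
*correspond bijectively, with the same periods, to the exceptional orbits of all the jumps.*

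*Proof.* We construct a vector field $X_y$ on $\mathbb R^3$, depending on $y\in\mathbb R^d$, one of whose coordinates is the parameter $s$ of the chain.

Put $J_0=[0,3c]$. Choose disjoint closed intervals $J_1,J_2,\dots$ in $(4c,1)$, centered at the jump times, such that condition 3 applies on a neighborhood of each. Each has a middle third, a *large third* on which $S_s$ is the larger set, and a *small third*. We call $3c$ and the endpoints of $J_1,J_2,\dots$ the *barriers*.

Choose a closed neighborhood $N$ of $\bigcup S_s\times\{s\}$ in $\mathbb R^d\times[0,1)$, with slices $N_s$ in a fixed compact subset of $U$, so thin that:

(a) $N_s$ is an isolating neighborhood of $S_s$ if $s$ is not in a middle third;

(b) over $J_i$, $i\ge1$, all the $N_s$ lie in one isolating neighborhood of the larger set, and over the small third they miss the exceptional orbits;

(c) the limit points of $N_s$ as $s\to1$ lie in $S_\infty$.

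Let $E\subset\operatorname{int}N$ be a smaller closed neighborhood. Let $\kappa(y,s)\ge0$ be smooth on $\mathbb R^d\times\mathbb R$, with zero set $\overline E\cup\{s\le c\}$. Let $B$ be a closed ball containing $U\cap g(U)$, the $N_s$ and the supports of the $A_s$. Choose a smooth function $\epsilon\colon(-\infty,1)\to(0,1]$, constant for $s\le c$, such that
$$\kappa(y,s)\ge10\,\epsilon(s)\quad\text{if } y\in B,\ \ 2c\le s<1,\ \ (y,s)\notin N.\tag{2.1}$$

For $i\ge1$, let $\chi_i\colon\mathbb R^d\to[0,1]$ be smooth, equal to $1$ on the exceptional orbits of the $i$th jump and to $0$ on its smaller set. Let $\beta_i(s)$ be smooth, supported in $\operatorname{int}J_i$, and equal to $2$ near the middle third. On each outer third let it be monotone and take the value $1$ just once. Put $\chi(y,s)=\sum\chi_i(y)\beta_i(s)$.

Write $q=(\tau,s,\zeta)$. For $s<1$ use the coordinates $(\sigma,s,\zeta)$, where $\sigma=\tau/\epsilon(s)$, and set
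$$W=\nu(\sigma)\big((\sigma^2-1)\partial_\sigma-\sigma\partial_s-\zeta\partial_\zeta\big).$$
Here $\nu\ge0$ is smooth and is positive exactly on $(-4,4)$. In the region $|\sigma|<4$ this field has neither zeros nor closed orbits.

For each barrier $t$, block the segment $\{s=t,\ |\sigma|\le1,\ \zeta=0\}$. Use plugs in $\{|\sigma|<2,\ |\zeta|<1\}$ that lie over a short interval about $t$, on which $\chi=0$ and $G_s$ is constant. We call them the *inner plugs* and denote the resulting field by $W'$.

Let $Q=\{|\tau|\le5,\ 0\le s\le2,\ |\zeta|\le2\}$. Let $\theta(q)\ge0$ be smooth, equal to $1$ on $\{|\tau|\le3,\ s\le1,\ |\zeta|\le1\}$, and zero near the five faces of $Q$ other than $s=0$. Let $\kappa_0(q)\ge0$ be smooth, with zero set the closure of $\{|\sigma|\le3,\ s<1,\ |\zeta|\le1\}$. For $y$ near $B$ and $q$ near $Q$, define
$$X_y=\delta(s)\big(W'-\theta\nu\chi\,\partial_s\big)+(\theta\kappa+\kappa_0)\,\partial_\tau .\tag{2.2}$$
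The smooth function $\delta>0$ is to tend to zero so rapidly as $s\to1$ that the first term extends smoothly by zero to $s\ge1$. Below we impose further positive upper bounds on $\delta$, on a locally finite family of compact intervals. These bounds depend only on the data already chosen. After multiplying $\delta$ by a suitable constant less than $1$, the closed orbits of $\delta W'$ in the inner plugs have irrational periods.

Near $\partial Q$ the field (2.2) is independent of $y$ and has no zeros. On $\partial Q$ it is a negative multiple of $\partial_\tau$ only at the origin. There, on the face $s=0$, it is to first order a positive multiple of $(-1,-\tau,-\zeta)$. Its degree on $\partial Q$ is therefore $-1$, which is the degree of the linear field $X_0(q)=(\log\lambda)q$.

By Hopf's theorem the field extends over the complement of $Q$, independently of $y$ and without zeros, so as to equal $X_0$ outside a ball. Block the closure of the part of this ball outside $Q$, using *outer plugs* in a thin neighborhood of that set. Adjust the speed so that their closed orbits have irrational periods. Finally, for $y$ outside $B$, interpolate so that $X_y=X_0$ for large $y$.

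Let $\Psi_y$ be the time-one map of $X_y$. Put $\hat A_q=A_{\vartheta(q)s}$, where $\vartheta$ is a smooth, compactly supported function equal to $1$ on $Q$ and on the plugs. Define
$$F(y,q)=(y',\Psi_{y'}(q)),\qquad y'=\hat A_q\,g(y).$$
This map has the required form. The isotopy is obtained by scaling $\vartheta$ to zero and deforming $X_y$ linearly to $X_0$.

Now consider a periodic orbit of $F$. Number its coordinates so that $q_{k+1}=\Psi_{y_k}(q_k)$ and $y_{k+1}=\hat A_{q_{k+1}}g(y_k)$, and let $s_k$ be the $s$-coordinate of $q_k$. Each $y_k$ lies in $U\cap g(U)$ or in the support of some $A_s$, hence in $B$. The trajectories from $q_k$ to $q_{k+1}$ form a closed curve, possibly constant, that is traversed in integer time. It cannot be contained in an outer plug. After straightening it in the outer plugs, it therefore lies in $Q$.

The $s$-component of (2.2) vanishes for $s\ge1$, so the curve lies entirely in $\{s\ge1\}$ or entirely in $\{s<1\}$. In the first case $\tau$ is nondecreasing, so $\theta\kappa+\kappa_0$ vanishes along the curve. Then $s=1$ and, by (c), the $y_k$ form a periodic orbit of $G_1$ in $S_\infty$. This is excluded.

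Thus $s<1$. Since $\sigma$ increases wherever $|\sigma|\ge2$, we have $|\sigma|<2$ on the curve. Since $|\zeta|$ then decreases wherever $|\zeta|\ge1$, we also have $|\zeta|<1$. In particular $\theta=1$ and $\kappa_0=0$ on the curve, and it meets outer plugs only near $s=0$.

For sufficiently small $\delta$,
$$(y_k,s_k)\in N\quad\text{whenever } s_k\ge2c.\tag{2.3}$$
Otherwise (2.1) would make $\sigma$ increase by more than $4$ in one unit of time.

We claim next that $\kappa=0$ on the curve whenever $s$ lies outside the $J_i$ or in one of the short intervals about the barriers. For $s$ in a compact interval of such values, there are $\ell$ and $\delta_0>0$ with the following property: if
$$(y_k,s_k)\in N,\qquad y_{k+1}=G_{s_{k+1}}(y_k),\qquad |s_k-s|\le\delta_0\qquad(|k|\le\ell),$$
then $(y_0,s)\in E$. If this were false, a limit would give an entire $G_s$-orbit in $N_s$ that is not in $S_s$, contrary to (a). For small $\delta$, the claim now follows from (2.3).

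The curve therefore follows $\delta W'$ near the barriers. It is not contained in an inner plug, and we may straighten it in these plugs as well. The straightened curve has $|\sigma|\le1$ and $\zeta=0$, so its $s$-coordinate never equals a barrier. It cannot lie between two consecutive intervals $J_i$, because it would be a zero or a closed orbit of $W$. Hence it lies over one $J_i$, and the $y_k$ form a periodic orbit of the single map $G_s$, $s\in J_i$.

If $i=0$, this orbit lies in $S_s$ by condition 1. Then $\kappa=\chi=0$ along the curve, which is again impossible. If $i\ge1$, the orbit lies in the larger set by (b) and (2.3). It is not in the smaller set, for the same reason as before, so it is exceptional. Thus
$$\dot s=-\delta\nu\,(\sigma+\beta_i(s)),$$
which is negative where $\beta_i>1$.

By (b) and (2.3), no $s_k$ is in the small third. For small $\delta$, the curve therefore enters that third at most where $\beta_i=2$. If the curve met $\{\beta_i>1\}$, one of its extreme values of $s$ would occur there, which is impossible. So it lies over the large third, where $\kappa=0$. It follows that $\sigma$ is constantly $\pm1$ and that $\beta_i(s)=-\sigma$. Hence the curve is the unique point over the large third with $\sigma=-1$, $\beta_i(s)=1$ and $\zeta=0$. Conversely, this point and an exceptional orbit give a periodic orbit of $F$ of the same period. $\square$

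## 3. Deformations of horseshoes.

Throughout this section $I=[-1,1]$ and $r\ge5$. Either all the self-embeddings considered in $\mathbb R^r$ preserve orientation, or all reverse it. Let $\mathcal E$ be the space of such embeddings $I^r\to\mathbb R^r$, each equipped with a lift of its derivative to the universal cover of the relevant component of $GL_r(\mathbb R)$. It is homotopy equivalent to that cover, so it is connected and simply connected.

By the disc theorem, an embedding of finitely many disjoint cubes in $\operatorname{int}I^r$ extends to an element of $\mathcal E$. By isotopy extension, a path of such embeddings, in which the cubes may also move, extends to a path in $\mathcal E$ with prescribed initial point.

A *signed graph* $\Gamma$ is a finite directed graph with a sign on each edge and a *Morse index* $j$, $2\le j\le r-2$, at each vertex. The two ends of an edge have the same Morse index. A *placement* of $\Gamma$ consists of disjoint, positively oriented, smoothly embedded cubes $I^j\times I^{r-j}$, one for each vertex, and affine embeddings
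$$\xi_e\colon I^j\to\operatorname{int}I^j,\qquad \eta_e\colon I^{r-j}\to\operatorname{int}I^{r-j}$$
for each edge $e$. The sign of $\det\xi_e$ is the sign of $e$. The $\xi_e$ of the edges leaving a vertex have disjoint images, and so do the $\eta_e$ of the edges entering a vertex. The *strip* of $e$ is $\xi_e(I^j)\times I^{r-j}$, in the cube of its initial vertex. It is required to lie in $\operatorname{int}I^r$.

An embedding $g$ *realizes* the placement if, near each strip,
$$g(\xi_e(x),y)=(x,\eta_e(y))$$
in the coordinates of the initial and terminal vertices of $e$. The entire orbits in the strips form an isolated invariant set, the *horseshoe*, which is conjugate to the shift on bi-infinite edge paths. A closed path of length $n$ gives a fixed point of $g^n$ whose index is $(-1)^j$ times the product of its signs. We write $L_n(\Gamma)$ for the sum of these indices, and $a_n(\Gamma)=\frac1n\sum_{k\mid n}\mu(n/k)L_k(\Gamma)$.

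A *transition* along a path in $\mathcal E$ is a finite succession of continuations and of jumps without exceptional orbits. If an isolated invariant set maps continuously and equivariantly to a shift space, the preimage of a subshift of finite type is again isolated. In particular, a path of placements gives a continuation of every such subshift.

**Lemma 3.1.** *Two elements of $\mathcal E$ that realize placements of $\Gamma$ are joined by a smooth path that realizes a path between these placements.*

*Proof.* Contract the placements toward the origin and match their cubes by the disc theorem. Then shrink the images of the $\xi_e$ and $\eta_e$ and move them into position. This is possible because both factors have dimension at least $2$, and corresponding determinants have equal signs. By isotopy extension we may now assume that the two embeddings agree on a union $C$ of disjoint cubical neighborhoods of the strips.

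Rotating a shrunken $\xi_e$ through a full turn changes the lift of the derivative on its strip and on no other strip. So we may assume that the lifts agree on $C$ too. The space of embeddings of $C$ with lifted derivative is simply connected, since it is homotopy equivalent to the product of an ordered configuration space of $\mathbb R^r$ and spin groups. Restriction from $\mathcal E$ to this space is a fibration with connected total space. Its fibers are therefore connected. $\square$

**Lemma 3.2.** *Let $\Gamma'$ and $\Gamma''$ be copies of one signed graph, with constant Morse indices $j$ and $j+1$. For any signed graph $\Gamma$, there is a transition from a horseshoe of $\Gamma$ to a horseshoe of $\Gamma\sqcup\Gamma'\sqcup\Gamma''$.*

*Proof.* Place $\Gamma'$ in $\mathbb R^{r-1}$ and multiply its strip maps by increasing embeddings $\omega_t\colon[-2,2]\to\mathbb R$ with $\omega_t(\pm2)>\pm2$. Let $\omega_0$ have no fixed point. Let $\omega_1$ have exactly two, one attracting and one repelling, and be affine near both. Put a scaled copy of this family away from a placement of $\Gamma$.

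The entire orbits in the product strips form a continuation, which is empty at $t=0$. At $t=1$ it contains horseshoes of $\Gamma'$ and $\Gamma''$ and no other periodic points. Jump to their union. $\square$

Regard a finite set $\mathcal A$ of signed symbols as a graph with one vertex. For a function $\phi$ on $\mathcal A$, let $\mathcal A_\phi$ be the graph whose vertices are the values of $\phi$. It has an edge $(a,v)$ from $\phi(a)$ to $v$, with the sign of $a$, for every symbol $a$ and vertex $v$. A sequence $(x_i)$ of symbols corresponds to the edge path $(x_i,\phi(x_{i+1}))$.

Place $\mathcal A$ so that the images of the $\xi_a$ with $\phi(a)=v$ lie inside an affine cube $C_v$, these cubes being disjoint. An embedding that realizes this placement also realizes a placement of $\mathcal A_\phi$, with vertex cubes $C_v\times I^{r-j}$ and with the same horseshoe. We call this *grouping by $\phi$*. Grouping the $\eta_a$ instead gives the edge paths $(\phi(x_{i-1}),x_i)$.

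Now let $\mathcal A$ be a finite power of $\mathbb F_2$ and let $\Sigma=\mathcal A^{\mathbb Z}$. A point of $\Sigma$ consists of finitely many binary sequences, its *tracks*. Three of the tracks are named $o$, $b$ and $h$, and the sign of a symbol is $(-1)^o$. A *gate* is an automorphism of $\Sigma$ of one of the following kinds.

(i) To a track other than $o$, add at each place $i$ a fixed function of the remaining tracks at the places $i,i+1$, or at the places $i-1,i$.

(ii) For a track $c$ other than $o$, replace $o_i$ by $o_i+c_i+c_{i+1}$.

There are finitely many gates. For a subshift $K\subseteq\Sigma$ of finite type, define two more:
$$\hat K=\{x:\ \text{replacing each } b_i \text{ by } b_{i+1}+h_ib_i \text{ gives a point of } K\},$$
$$K^\circ=\{x:\ h\equiv1,\ \text{and replacing } o \text{ by } o+b \text{ gives a point of } K\}.$$
Fix $g_*\in\mathcal E$ realizing a placement of two copies of $\mathcal A$, with Morse indices $2$ and $3$. Let $K^+$ and $K^-$ be the respective copies of $K$ in its horseshoe.

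**Lemma 3.3.** *There are finitely many loops $g_t$ in $\mathcal E$, based at $g_*$, along which there are the following transitions for every subshift $K$ of finite type:*

*(1) from $K^+$ to $(\gamma K)^+$, for each gate $\gamma$;*

*(2) from $\emptyset$ to $K^+\cup K^-$;*

*(3) from $K^+$ to $\hat K^+\cup(K^\circ)^-$.*

*The loops can be divided into finitely many arcs, over each of which there is a compact invariant set of $(u,t)\mapsto(g_t(u),t)$ with a continuous equivariant map $\pi$ to $\Sigma$. These do not depend on $K$, and the sets occurring in the transitions lie in $\pi^{-1}(K)$.*

*Proof.* (1) Let $\phi$ forget the track that $\gamma$ changes. By Lemma 3.1, pass to a placement grouped by $\phi$, on the appropriate side. The gate acts on edge paths by a permutation of the edges that fixes their endpoints. Relabeling the edges by this permutation gives a second placement, realized by the same embedding.

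For a gate of kind (i), the signs are unchanged. For kind (ii), they are restored by negating the first coordinate of both factors in each vertex cube with $c=1$. Join the two placements by Lemma 3.1 and return to $g_*$.

(2) Use the path of Lemma 3.2 for $\mathcal A$, keeping only the orbits over $K$. Join its beginning to $g_*$ arbitrarily, and its end by Lemma 3.1.

(3) Let $\omega_0(w)=1+(w-1)/10$. Let $\omega_1$ be an odd function on $[-2,2]$ with positive derivative whose only fixed points are $0,\pm1$. We require that it equal $3w$ near $0$ and $\omega_0$ near $[\frac12,2]$. Place $\mathcal A$ in $\mathbb R^{r-1}$ with Morse index $2$. Over the strip of a symbol with entries $b,h$, let the last coordinate be mapped by
$$w\mapsto(-1)^b\big((1-t)w/10+t\,\omega_h(w)\big),\qquad 0\le t\le 1.$$
Choose the orientations of the $\eta_a$ to compensate for $(-1)^b$, and scale into $I^r$.

At $t=0$ we have a placement of $\mathcal A$ with Morse index $2$, which we join to $g_*$. Since $[-2,2]$ is always mapped into its interior, the entire orbits over $K$ form a continuation.

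At $t=1$ the interval $(-1)^c[\frac12,\frac32]$, $c\in\mathbb F_2$, is mapped affinely into the interior of the interval with label $b+hc$. This realizes a graph of Morse index $2$ with edges $(c,a)$ from $c$ to $b+hc$. That graph is isomorphic to $\mathcal A_\phi$ for $\phi=b$: replace the entry $b$ of $a$ by $c$. The orbits over $K$ become $\hat K$.

Near $w=0$, the symbols with $h=1$ realize a graph with one vertex, Morse index $3$ and signs $(-1)^{o+b}$. It becomes a subgraph of $\mathcal A$ when $o$ is replaced by $o+b$, and the orbits over $K$ become $K^\circ$.

A periodic orbit on which some $h_i=0$ lies in the first of these horseshoes. One with $h\equiv1$ has $w\in\{0,\pm1\}$. We may therefore jump to $\hat K\cup K^\circ$ without exceptional orbits, and return to $g_*$ by Lemma 3.1.

In each case $\pi$ records the original sequence of symbols. $\square$

## 4. The periodic orbits of a horseshoe.

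This section is devoted to the following result.

**Theorem 4.1.** *Let $d\ge7$, and let $g\colon U\to\mathbb R^d$ be as in Section 2, with $I^d\subset U$. Suppose $g$ realizes a placement of $\Gamma$ whose horseshoe contains all periodic points of $g$. Then there is a chain for $g$ with exactly one exceptional orbit of period $n$ if $a_n(\Gamma)\ne0$, and none otherwise.*

Let $\ell\ge2$ be at least the number of edges of $\Gamma$. The tracks of $\Sigma$ will be:

- the track $o$;
- the *main tracks*, namely $b$, $h$, a track $v$, and enough *code tracks* to carry at least $2\ell$ symbols;
- one *copy track* for each main track;
- two *spare tracks*.

Fix the Thue–Morse sequence, which contains no nonempty word repeated three times in succession. Let $\Theta_n$ be the set of binary sequences in which each word of length $n$ is a concatenation of at most two words of that sequence. Let $\Sigma_n$ be the set of points of $\Sigma$ having some track in $\Theta_n$. These sets are compact, invariant and decreasing, $\Sigma_0=\Sigma$, and
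$$\textstyle\bigcap_n\Sigma_n\ \text{ contains no periodic point.}\tag{4.1}$$

The next lemma is an instance of the method of Ben-Or and Cleve [4]; compare [16].

**Lemma 4.2.** *Let $p$ be a main or copy track, and let $\Phi$ be a sliding block function of the tracks other than $p$ and the spare tracks. Then adding $\Phi$ to $p$ is a product of gates that change only $p$ and the spare tracks.*

*Proof.* Call these three tracks $p_1=p,\ p_2,\ p_3$. Consider the ring of operators generated by the shift, its inverse, and multiplication by each of the other tracks. For $R$ in this ring and $i\ne j$, let $E_{ij}(R)$ add $Rp_j$ to $p_i$. This is a gate if $R$ is a generator or the identity.

We have $E_{ij}(R)E_{ij}(R')=E_{ij}(R+R')$. For distinct $i,j,k$, the commutator of $E_{ik}(R)$ and $E_{kj}(R')$ is $E_{ij}(RR')$. So every $E_{ij}(R)$ is a product of gates.

Now $\Phi$ is a polynomial in shifted tracks, so $\Phi=R\mathbf 1$ for some $R$, where $\mathbf 1$ is the constant sequence. Apply $E_{12}(R)$, add $\mathbf 1$ to $p_2$, and repeat these two steps. $\square$

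A *state* is a finite unordered list of terms $K^\pm$. The *moves* are the three replacements of Lemma 3.3, the replacement of $(K\cup K')^+$ by the terms $K^+,K'^+$ for disjoint $K,K'$, and the inverses of these. Two states are *$n$-equivalent* if they are connected by moves in which all subshifts lie in $\Sigma_n$. By move (2), the classes form an abelian group. We write $[K]$ for the class of $K^+$, so that $K^-$ represents $-[K]$.

Let $L_k[K]$ be the sum of $(-1)^{o_1+\dots+o_k}$ over the points of $K$ fixed by the $k$th power of the shift, and extend additively. This is the fixed point index of $g_*^k$ at $K^+$. By the homotopy and additivity properties of the index, it is preserved by all moves.

Call a subshift $K$ of finite type *$n$-admissible* if:

- its copy and spare tracks vanish, and its track $v$ lies in $\Theta_n$;
- it has no periodic point of period at most $n$;
- its entropy is at most $\log\ell$, and for each $k$ it has at most $\ell^k$ periodic orbits of period dividing $k$.

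Let $O_n$ be the following orbit of period $n$. The track $b$ has a single $1$ in every $n$ places, and $v$ restarts the Thue–Morse sequence at each of these. The track $h$ is constantly $1$, and the other tracks vanish.

**Lemma 4.3.** *If $K$ is $(n-1)$-admissible, then $[K]$ is $(n-1)$-equivalent to an integer combination of $[O_n]$ and classes of $n$-admissible subshifts.*

*Proof.* We use two theorems of Krieger [12], [13, Section 10.1]. The first states that a subshift embeds in a full shift if it has smaller entropy and, for each $k$, no more points of period $k$. Our $K$ has at most $k\ell^k\le\frac12(2\ell)^k$ points of period $k$. A full shift on $2\ell$ or more symbols has at least $\frac12(2\ell)^k$. So $K$ embeds in the code tracks.

The second is the marker lemma. Since $K$ has no period less than $n$, there is a binary sliding block function on $K$ whose consecutive $1$'s are at distances between $n$ and $2n-1$.

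Define a conjugate copy $K'$ of $K$ by keeping $o$ and rewriting the main tracks as follows. The code tracks carry the embedding and $b$ carries the markers. The track $v$ restarts the Thue–Morse sequence at each marker, so it lies in $\Theta_n$. Finally, $h_i=1$ exactly when the code symbols at $i$ and $i+n$ agree.

By Lemma 4.2, gates take $K$ to $K'$ in four steps:

1. Write the new main tracks on the copy tracks.
2. Erase the old main tracks, which are block functions of the new ones.
3. Add the copy tracks to the main tracks.
4. Add the main tracks to the copy tracks.

During each step the old or the new $v$ is left intact on some track. Thus, up to $(n-1)$-equivalence,
$$[K]=[K']=[\hat K']-[K'^\circ].$$

The shift $\hat K'$ extends $K'$ by a binary sequence $c$ satisfying $c_{i+1}=b_i+h_ic_i$. The extension is at most two-to-one, so it does not raise entropy. An orbit of $K'$ of period greater than $n$ has some $h_i=0$, and hence has a unique lift, of the same period. An orbit of period $n$ has $h\equiv1$ and one marker per period, so it lifts to a single orbit of period $2n$. It follows that $\hat K'$ is $n$-admissible.

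The set $K'^\circ$ is a finite union of orbits of period $n$, which we separate. Let $O$ be one of them. If the sum of $o$ over a period is odd, use $[O]=[\hat O]-[O^\circ]$. Here $\hat O$ is an $n$-admissible orbit of period $2n$, and the corresponding sum for $O^\circ$ is even.

We may therefore assume that the sum is even. Then $o_i=c_i+c_{i+1}$ for an $n$-periodic sequence $c$. On $O$, both $c$ and the code tracks are block functions of $b$. Write $c$ on a copy track and apply a gate of kind (ii). Then erase $c$ and the code tracks. This takes $O$ to $O_n$ without changing $v$. $\square$

**Proof of Theorem 4.1.** Use Lemmas 3.1 and 3.2 with $r=d$. Given the part of $\Gamma$ of Morse index $j\ge4$, create copies of it with indices $j-2$ and $j-1$. Then cancel the copies with indices $j-1$ and $j$. After finitely many such transitions only the Morse indices $2$ and $3$ occur, and neither the $L_k(\Gamma)$ nor the number of edges has changed.

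Write each edge as a symbol, with its sign on $o$, its name on the code tracks, and zero elsewhere. The edge paths form $0$-admissible subshifts $K_2$ and $K_3$. Our initial state is $K_2^+,K_3^-$.

We next describe an infinite sequence of stages. At stage $n$, apply Lemma 4.3 to every term. This gives $c_n[O_n]$ plus a combination of $n$-admissible terms. Then discard $c_n[O_n]$. The remaining terms have $L_n=0$, so $L_n(\Gamma)=\sum_{k\mid n}kc_k$. Hence $c_n=a_n(\Gamma)$.

The discarding is done by one further operation, a *merger*, which replaces $j\ge2$ copies of $O_n^+$, or of $O_n^-$, by a single copy. If $c_n\ne0$, we create a pair $O_n^+,O_n^-$, merge $|c_n|+1$ equal terms, and cancel the pair that remains. We must realize all the stages by a chain whose only exceptional orbits are one for each merger.

Apply Lemma 3.3 with $r=d-2$, and write $y=(u,z)\in\mathbb R^{d-2}\times\mathbb R^2$. In the interior of the square $I^2$ take a disc $D$ about $0$, together with disjoint arcs having their ends on $\partial D$, one for each loop. Since $\mathcal E$ is simply connected, there is a smooth family $g_z$, $z\in I^2$, that equals $g_*$ on $D$ and runs through the loops on the arcs. Define an embedding of $I^d$ by
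$$G(u,z)=(g_z(u),z).$$

We represent a state by placing its terms over distinct points of $D$. Let $V$ be a compactly supported vector field in the $z$-directions that equals $-(z-z_0)$ near each term $S\times\{z_0\}$. For any $\rho>0$, follow $G$ by the time-one map of $\rho V$. Near the term, the composite is
$$(u,z)\mapsto\big(g_z(u),\,z_0+e^{-\rho}(z-z_0)\big).$$
Thus $S\times\{z_0\}$ is an isolated invariant set of the composite whenever $S$ is one for $g_{z_0}$. The same holds with parameters.

By varying $V$ we can therefore move the terms independently in $D$. We can bring two terms over one point when their $u$-sets are disjoint, and separate them again. We can also carry terms around an arc, performing the transition of Lemma 3.3. So every move is realized by continuations and jumps without exceptional orbits.

For a merger of $j$ copies of an orbit $O$, use a rescaled complex coordinate $z$ on an unoccupied part of $D$. Put the copies over the $j$th roots of unity, and let $\Delta=\{|z^j-1|\le2\}$. Deform $V$ linearly until it equals $-\operatorname{grad}|z^j-1|^2$ near $O\times\Delta$. The roots remain sinks during this deformation.

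Now jump to the set of all entire orbits in $O\times\Delta$. The only other critical point is $0$, so $O\times\{0\}$ is the only exceptional orbit. The gradient field and the field $-z$ both point strictly into $\Delta$. Linear interpolation between them continues the new set to the single orbit $O\times\{0\}$, as required.

To begin the chain, place the initial state over $z=0$, with $V=-z$ and $\rho=1$. The resulting embedding realizes a placement in $\mathbb R^d$ of two copies of $\mathcal A$. If symbols are grouped by the initial vertex of the edge they name, with an extra class for the unused symbols, then $\Gamma$ is a subgraph of the grouped graphs. So Lemma 3.1 continues the horseshoe of $\Gamma$ to the initial state. By isotopy extension, this finite part of the chain has the form $A_sg$ on $I^d$.

Let the stages occupy consecutive intervals converging to $s=1$. They give a smooth family $V_s$, $s<1$, with supports in a fixed compact set. The function $\rho(s)>0$ is at our disposal. Choose it constant near each jump time, and so rapidly decreasing that $\rho(s)V_s$ extends smoothly by zero to $s\ge1$. Then $A_s$ is a smooth family and $G_1=G$ on $I^d$.

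During stage $n$ all subshifts lie in $\Sigma_{n-1}$. Consequently a point of $S_\infty$ over $D$ lies in the horseshoe of $g_*$ and has its sequence in $\bigcap\Sigma_n$. A point of $S_\infty$ over an arc lies in one of the finitely many sets $\pi^{-1}(\bigcap\Sigma_n)$ of Lemma 3.3. By (4.1), neither is periodic under $G$. $\square$

## 5. Isotopy classes of diffeomorphisms.

In this section $M$ and $f$ are as in Theorem 1.1, and $d=m-3$.

There is a Morse function on $M$ with one minimum, one maximum and no critical point of index $1$ or $m-1$ [14, Section 8]. Modify it near the minimum to have the form $(|x|^2-\epsilon)^2+|y|^2$, where $x\in\mathbb C^2$. This produces a $3$-sphere $S_-$ of minima and a critical point of index $4$. Produce a $3$-sphere $S_+$ of maxima in the same way. By *critical points* we mean the nondegenerate ones.

Let $\varphi_t$ be a descending gradient-like flow that has the form $(e^tx,e^{-t}y)$ near each critical point $p$. The flow extends these coordinates along the unstable and stable manifolds $W^u(p)$ and $W^s(p)$.

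By the disc theorem we may assume that, near $S_\pm$, the map $f$ multiplies $x$ by a fixed unit complex number of infinite order and acts on $y$ by the identity or a reflection. We may also assume that it commutes with the flow there.

A *block structure* is a partition of the critical points into linearly ordered blocks such that:

- for $p\ne p'$, $W^u(p)$ meets $W^s(p')$ only if $p'$ is in a lower block;
- $f(W^u(p))$ meets $W^s(p')$ only if $p'$ is in a lower block, or if $p$ and $p'$ have the same block and the same index, in which case the intersection is transverse.

Let $\mathcal U_i$ be the union of $S_-$ and the unstable manifolds of the blocks up to $i$. Let $\mathcal S_i$ be the union of $S_+$ and the stable manifolds of the blocks from $i$ on. These sets are compact, and $f(\mathcal U_i)\cap\mathcal S_i$ is discrete, hence finite. Its points, with their intersection signs, are the edges of a signed graph $\Gamma_i$ whose vertices are the points of block $i$.

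**Lemma 5.1.** *After a change of the flow and an isotopy of $f$, both away from $S_\pm$, there is a block structure with a distinguished middle block such that:*

*(i) the indices lie in $[2,m-5]$ in the middle block and below it, and in $[5,m-2]$ above it;*

*(ii) $L_n(\Gamma_i)=0$ for all $n$, for every block other than the middle one.*

*Proof.* By general position, the partition by index is a block structure. Let $\Gamma(k)$ be the graph for index $k$. Let $\mathcal U$ and $\mathcal S$ be the unions of the unstable and of the stable manifolds of all critical points. Both have codimension at least $2$.

For each $k$ choose a generic flow line from $S_+$ to $S_-$, and a thin invariant tube $T_k$ around it. After a small perturbation of $f$, the tubes miss each other, all the $f(T_{k'})$, and the sets $\mathcal U$, $\mathcal S$, $f(\mathcal U)$ and $f^{-1}(\mathcal S)$. Since $f$ commutes with the flow near $S_\pm$, these conditions need only be checked on a compact set away from $S_\pm$.

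In separate subtubes of $T_k$, create a standard cancelling pair of critical points of indices $j,j+1$ for each vertex of $\Gamma(k)$. If $k\le m/2$, take $j\in\{2,3\}$ with $j-k$ odd, and put the lower members in block $k$. If $k>m/2$, take $j\in\{4,5\}$ with $j+1-k$ odd, and put the upper members in block $k$. The remaining members of all the pairs form the middle block, which is placed between the blocks with $k\le m/2$ and those with $k>m/2$. This is a block structure satisfying (i), and so far the new vertices have no edges.

The two unstable manifolds of a pair form a manifold $P$ whose boundary is that of the lower member. The two stable manifolds form a manifold $P^*$ whose boundary is that of the upper member. For an edge of $\Gamma(k)$, take $P$ for its initial vertex and $P^*$ for its terminal vertex. Push $f(P)$ along an arc from $f(\partial P)$ to $\partial P^*$ until the two manifolds clasp. The local model is the passage of
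$$\mathbb R^j\times0\times(-\infty,t]\qquad\text{into}\qquad 0\times\mathbb R^{m-j-1}\times[0,\infty)$$
as $t$ becomes positive.

By general position, the interior of the arc misses all stable manifolds of critical points and the images of all their unstable manifolds. So the move preserves the block structure. It creates one edge between the lower members and one between the upper members. By rotating $f(P)$ before the crossing, we can prescribe the sign of either one of these edges.

We may therefore give the new vertices of block $k$ a copy of $\Gamma(k)$, with the same signs. Their index has parity opposite to that of $k$, which proves (ii). $\square$

We now apply the fitting procedure of [18] and [19]. Consider a block $i$ that is not above the middle one. At a critical point of index $j$, write the coordinates as $(x,y,q)\in\mathbb R^j\times\mathbb R^{d-j}\times\mathbb R^3$. Slide each point of $f(\mathcal U_i)\cap\mathcal S_i$ along its stable manifold into $\{q=0\}$. By transversality and the disc theorem, make $f$ near the corresponding point a product of affine isometries of the three factors, the last being the identity. These isotopies have their supports away from $f(\mathcal U_{i-1})$ and $\mathcal S_{i+1}$, so they preserve the block structure and its graphs. Treat the blocks above the middle one in the same way, using $f^{-1}$ and the reversed flow.

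The Morse function can be rearranged to be constant on each block and increasing with the blocks [14, Section 4]. Number the blocks from $1$, and let $M_0$ be a small tubular neighborhood of $S_-$. We obtain manifolds $M_0\subset N_1\subset M_1\subset N_2\subset\cdots$, up to the middle block. Here $N_i$ is $M_{i-1}$ with a collar, and $M_i$ is $N_i$ with a coordinate handle $D^j\times D^{d-j}\times D^3$ attached for each point of block $i$. Each $N_i$ is simply connected.

Replace $f$ by $\varphi_Tf\varphi_T$ with $T$ large. The flow carries $M_i$ and $N_{i+1}$ close to $\mathcal U_i$, and the old map takes $\mathcal U_i$ off $\mathcal S_{i+1}$. So the new map satisfies
$$f(N_i)\subset\operatorname{int}M_{i-1},\qquad f(M_i)\subset\operatorname{int}M_i.\tag{5.1}$$
A point of the handles of block $i$ can be mapped into these handles only by passing near one of the finitely many intersection points. Such points therefore form strips $\xi_e(D^j)\times D^{d-j}\times D^3$, one for each edge of $\Gamma_i$, near which
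$$f(\xi_e(x),y,q)=(x,\eta_e(y),\lambda q),\qquad\lambda=e^{-2T}.\tag{5.2}$$
The maps $\xi_e,\eta_e$ are affine, with images close to $0$. The corresponding statements hold for $f^{-1}$ and the upper blocks. Near $S_\pm$ there are no periodic points, because of the irrational rotation. Thus all periodic points of $f$ lie in the horseshoes of the $\Gamma_i$.

**Lemma 5.2.** *Suppose (5.1) and (5.2) hold for block $i$. There is a diffeomorphism $\alpha$, supported in $\operatorname{int}M_i$ and isotopic to the identity, such that the periodic orbits of $\alpha f$ in $M_i$ are those of $f$ in $N_i$, together with exactly one orbit of period $n$ for each $n$ with $a_n(\Gamma_i)\ne0$.*

*Proof.* We may assume that $\Gamma_i$ has an edge. We shall enclose its horseshoe in a ball to which Theorem 2.2 applies. Corners are rounded where necessary.

Join the handles, in the pattern of a tree, by thin tubes cut out of $N_i$ along arcs in $\partial N_i\cap\partial M_i$. By (5.1) the tubes can be taken to miss $f(M_i)$. Let $N$ be the closure of what is left of $N_i$. Extend the coordinates $q$ over the tubes, so that the set $Z_0=\{q=0\}$ in the union of handles and tubes is a $d$-ball with a product neighborhood. Its boundary has an outer part in $\partial M_i$ and an inner part in $\partial N$.

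Let $C$ be the intersection of $Z_0$ with the strips. Because $j\ge2$ and $d-j\ge2$ for every handle, the outer part stays connected when $C$ is removed. Likewise, the inner part stays connected when $f(C)$ is removed.

Join the components of $C$, in the pattern of a tree, by disjoint arcs $\gamma$ in the outer part. Let $Y$ be the $d$-ball formed by $C$ and thin neighborhoods of these arcs in $Z_0$. Since $f(Z_0\setminus C)\subset N$, the manifold $Z_0\cup f(Y)$ is $Z_0$ with one $1$-handle attached for each $\gamma$. By (5.2), the product neighborhood of $Z_0$ extends over these $1$-handles so that $f$ multiplies $q$ by $\lambda$ over all of $Y$.

Let $R$ be the closure of $N\setminus f(M_i)$. The set $N\cap f(M_i)$ is the image of $M_i$ with its strips removed, which is a regular neighborhood of a complex of dimension at most $m-5$. As $N$ is simply connected, general position shows that $R$ is simply connected.

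Each $f(\gamma)$ lies in $\partial R$. Close it up to a circle by an arc in the inner part of $\partial Z_0$ that avoids $f(C)$ except at its ends. These circles can be taken disjoint, and they bound disjoint, properly embedded discs in $R$. The frame $\partial/\partial q$ along the circles extends to a normal $3$-frame over the discs, because the Stiefel manifold of $3$-frames in $\mathbb R^{m-2}$ is simply connected. Thicken the discs in the complementary directions. This gives $d$-dimensional $2$-handles that cancel the $1$-handles.

We have constructed a $d$-ball $Z\supset Y$ with a thin product neighborhood $Z\times D'$, where $D'$ is a small $3$-disc about $0$. This neighborhood misses $f(N)$. On $Y\times D'$ we have $f(y,q)=(g(y),\lambda q)$ for an embedding $g\colon Y\to Z$. The rest of $Z\times D'$ is mapped into $N\setminus(Z\times D')$.

Identify $\operatorname{int}Z$ with $\mathbb R^d$ and put $U=\operatorname{int}Y$. The set $U\cap g(U)$ lies in the compact subset $C\cap f(C)$ of $\operatorname{int}Z$. Cubes about the centers of the handles give a placement of $\Gamma_i$, realized by $g$, whose horseshoe contains all periodic points of $g$. By the disc theorem we can choose the identification so that its strips lie in $\operatorname{int}I^d$, with $I^d\subset U$.

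Theorems 4.1 and 2.2 now provide $\alpha$. After rescaling $q$, both the support of its isotopy and the periodic orbits of Theorem 2.2 lie in the interior of $Z\times D'$. Extend $\alpha$ by the identity.

We have $\alpha f=f$ on $N$ and $f(N)\subset N$, and $N$ contains all periodic points of $f$ in $N_i$. Any other periodic orbit of $\alpha f$ in $M_i$ avoids $N$. It must meet the interior of $Z\times D'$, since otherwise it would be an orbit of $f$ and so would lie in the horseshoe. Having met that interior, it can avoid $N$ only by remaining in $U\times D'$. Hence it is one of the orbits described in Theorem 2.2. $\square$

**Proof of Theorem 1.1.** Prepare $f$ as above, and let $\Gamma$ be the graph of the middle block. By the Lefschetz–Hopf theorem and Lemma 5.1(ii),
$$L(f^n)=\sum_iL_n(\Gamma_i)=L_n(\Gamma).$$
Therefore $a_n(\Gamma)=a_n(f)$ for all $n$.

Apply Lemma 5.2 to the blocks in turn, from the lowest to the middle one. Each application preserves (5.1) and (5.2) for the later blocks. The blocks below the middle contribute no periodic orbits. The middle block contributes exactly one orbit of period $n$ for each $n$ with $a_n(f)\ne0$. These changes do not affect $f^{-1}$ above the middle block.

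At a nondegenerate fixed point of $f^n$, the indices of $f^n$ and $f^{-n}$ differ by the factor $(-1)^m(\deg f)^n$, which does not depend on the point. So for $f^{-1}$ the upper blocks also have all their $L_n$ equal to zero. Their Morse indices for $f^{-1}$ lie in $[2,m-5]$. Apply Lemma 5.2 to $f^{-1}$ and these blocks, beginning with the highest. This removes all their periodic points and does not change $f$ on the part of $M$ already treated. The resulting diffeomorphism is isotopic to the original one and has precisely the stated periodic orbits. $\square$

## References

[1] M. Arkowitz and R. F. Brown, *The Lefschetz-Hopf theorem and axioms for the Lefschetz number*, Fixed Point Theory Appl. (2004), 1–11.

[2] I. K. Babenko and S. A. Bogatyi, *The behavior of the index of periodic points under iterations of a mapping*, Math. USSR-Izv. 38 (1992), 1–26.

[3] H. Barge and L. Hernández-Corbato, *On the growth rate inequality for self-maps of the sphere*, arXiv:2301.08543.

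[4] M. Ben-Or and R. Cleve, *Computing algebraic formulas using a constant number of registers*, SIAM J. Comput. 21 (1992), 54–58.

[5] P. Blanchard, R. Devaney and L. Keen, *The dynamics of complex polynomials and automorphisms of the shift*, Invent. Math. 104 (1991), 545–580.

[6] C. Conley, *Isolated Invariant Sets and the Morse Index*, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.

[7] A. Dold, *Fixed point indices of iterated maps*, Invent. Math. 74 (1983), 419–435.

[8] G. Graff and J. Jezierski, *On the growth of the number of periodic points for smooth self-maps of a compact manifold*, Proc. Amer. Math. Soc. 135 (2007), 3249–3254.

[9] L. Hernández-Corbato, A. Moreno-Becerra and J. J. Sánchez-Gabites, *Growth rate of periodic points on closed foliated surfaces*, arXiv:2611.35312.

[10] J. Jezierski, *Wecken's theorem for periodic points*, Topology 42 (2003), 1101–1124.

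[11] M. R. Kelly, *The Nielsen number as an isotopy invariant*, Topology Appl. 62 (1995), 127–143.

[12] W. Krieger, *On the subsystems of topological Markov chains*, Ergodic Theory Dynam. Systems 2 (1982), 195–202.

[13] D. Lind and B. Marcus, *An Introduction to Symbolic Dynamics and Coding*, Cambridge Univ. Press, 1995.

[14] J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton Univ. Press, 1965.

[15] C. Pugh and M. Shub, *Periodic points on the 2-sphere*, Discrete Contin. Dyn. Syst. 34 (2014), 1171–1182.

[16] V. Salo, *Universal groups of cellular automata*, Colloq. Math. 169 (2022), 39–77.

[17] M. Shub and D. Sullivan, *A remark on the Lefschetz fixed point formula for differentiable maps*, Topology 13 (1974), 189–191.

[18] M. Shub and D. Sullivan, *Homology theory and dynamical systems*, Topology 14 (1975), 109–132.

[19] S. Smale, *Stability and isotopy in discrete dynamical systems*, in Dynamical Systems (Salvador, 1971), Academic Press, 1973, 527–530.

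[20] F. W. Wilson, *On the minimal sets of non-singular vector fields*, Ann. of Math. 84 (1966), 529–536.

[21] J. Xavier, *A survey on the growth rate inequality for sphere endomorphisms*, arXiv:2512.19430.
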